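\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypo}[theorem]{Assumption}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}\def\DD{\mathbb{D}}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\Sp{\mathrm{Sp}}\def\SO{\mathrm{SO}}
\def\G{\Gamma}\def\qq{\mathfrak{q}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sym}{Sym}
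\DeclareMathOperator{\Fr}{Frob}\DeclareMathOperator{\tr}{Tr}

\title[Frobenius polynomials of noncongruence subgroups]{On the Frobenius polynomials\\ of noncongruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For noncongruence cusp forms, the role of the Hecke operators is played by Frobenius elements acting on Scholl's Galois representations. Let $\Gamma$ be any noncongruence subgroup of $\mathrm{SL}_2(\mathbb Z)$, of generalized level $N\geqslant 3$. We prove that for all large $k$ and all but one prime $\ell$, the $\ell$-adic monodromy group attached to $S_k(\Gamma\cap\Gamma(N))$ has a simple factor $\mathrm{SL}_n$, $\mathrm{Sp}_n$ or $\mathrm{SO}_n$ with $n\geqslant k-O(1)$. We deduce a theorem of Maeda type: for a density one set of primes, the Galois group of the Frobenius polynomial over any given number field has an alternating composition factor of degree at least $k/3$. In even weight both results hold for $\Gamma$ itself, apart from at most finitely many groups of each level.
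\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Popa's trace formula for Hecke operators~\cite{P1,P2} applies to subgroups $\G$ of finite index in $\SL_2(\Z)$, whether or not they are congruence subgroups. In the noncongruence case, however, almost all the operators $T_p$ factor through the forms on the congruence closure of $\G$~\cite{Th,Be}. The arithmetic of the remaining forms is carried by the Galois representation $W_k$, of dimension $2\dim S_k(\G)$, which Scholl~\cite{Sc1} constructed to explain the congruences of Atkin and Swinnerton-Dyer~\cite{ASD}. Its Frobenius traces obey a formula of Eichler--Selberg shape. For instance, if $\G\subset\G(N)$ with $N\ge3$, and $k\ge 3$, then at the good primes $v$ of a large enough field of definition
\[
\tr(\Fr_v,W_k)=-\sum_{y\in Y_\G(\FF_v)}p_{k-2}(t_y,\mathrm Nv)\;-\;\#\{\text{cusps}\},
\]
where $p_{k-2}$ is the Gegenbauer polynomial and $t_y$ is the Frobenius trace of the elliptic curve above $y$.

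For a congruence subgroup, the Hecke operators cut $W_k$ into pieces of dimension two. The characteristic polynomials $P_v$ of Frobenius therefore all split into quadratic factors over one number field. It is natural to ask how much of this structure survives for other groups. We show that very little does. Let $\G$ be \emph{any} noncongruence subgroup, let $N\ge3$ be such that $\G$ contains all conjugates of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$, and let $W_k$ be attached to $\G\cap\G(N)$. Then for all large $k$, and all primes $\ell$ with one possible exception, the $\ell$-adic monodromy group of $W_k$ has a simple factor
\[
\SL_n,\quad \Sp_n\quad\text{or}\quad \SO_n,\qquad\text{with } n\ge k-C(\G).
\]
Since $\dim W_k=O(k)$, this order of growth is optimal. Moreover, over any number field, almost every $P_v$ has a Galois group with a composition factor $A_m$, $m\ge k/3$. This is an analogue, up to a constant factor in the degree, of Maeda's conjecture on Hecke polynomials. For even $k$, and all but finitely many $\G$ with a given $N$, it is unnecessary to intersect with $\G(N)$.

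Earlier results concern particular groups, and they point in both directions. In small weight there are many examples in which $W_k$ comes from classical newforms or is potentially of $\GL_2$-type~\cite{LLY,ALLL,LLL}. On the other hand, Scholl~\cite{Sc3} used vanishing cycles to find groups for which inertia at a bad prime acts with a long Jordan block. He deduced in~\cite{Sc4} that in these examples the Galois image is open in a group of symplectic similitudes, of arbitrarily large dimension. This is the closest earlier work, and the idea of looking for a long Jordan block is Scholl's.

We show that such a block appears in an irreducible constituent whenever two cusps have the same reduction modulo some prime. No explicit model of the modular curve is needed, and neither is the semisimplicity of $W_k$ or the weight-monodromy conjecture. We then prove that such pairs of cusps exist. One proof uses the unbounded denominators theorem of Calegari, Dimitrov and Tang~\cite{CDT}, and the other uses the arithmetic Hodge index theorem, in the manner of Ihara~\cite{Ih} and Bost~\cite{Bo}.

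Section~\ref{sec2} contains the precise statements. The Jordan block is produced in Section~\ref{sec3}, and its consequences for monodromy groups and Frobenius polynomials are drawn in Section~\ref{sec4}. Section~\ref{sec5} deals with the cusps.

\section{Statement of results}\label{sec2}

Throughout, $\G$ is a subgroup of finite index in $\SL_2(\Z)$, and $N\ge 3$ is an integer such that $\G$ contains all conjugates of $\left(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\right)$. We then say that $\G$ has \emph{level} $N$, without requiring $N$ to be minimal. We write $\iota:Y\to X$ for the open and compact modular curves of $\G$, and $j:X\to\PP^1$ for the $j$-invariant. The weight is $k=w+2\ge3$. The letter $C$ denotes constants that may depend on $\G$, but not on $k$ or $\ell$.

\subsection{Scholl's representations}\label{s2.1}
Let $\wt\G$ be the intersection of $\G(12N)$ with the conjugates of $\G$, and let $\iota:\wt Y\to\wt X$ be its modular curves. The map $\wt X\to X(12N)$ is \'etale. Choose a number field $F\ni\zeta_{12N}$ over which this map, the action of $\SL_2(\Z)/\wt\G$ and all cusps are defined. For congruence subgroups we use the standard models. Let $f:\wt E\to\wt Y$ be the universal elliptic curve, and set
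\[
\cF=\Sym^wR^1f_*\Q_\ell,\qquad W=W_{k,\ell}(\G)=H^1(\wt X_{\ov F},\iota_*\cF)^{\G/\wt\G}.
\]
We denote by $G_\ell=G_{k,\ell}(\G)$ the Zariski closure of the image of $\Gal(\ov F/F)$ acting on the semisimplification of $W$. By a \emph{constituent} of $W$ we mean an irreducible subquotient of $W\otimes\ov\Q_\ell$. We use the following known facts.

\begin{itemize}
\item[(F1)] The space $W$ is the image of an algebraic projector on $H^{k-1}$ of a smooth projective Kuga--Sato variety~\cite{D1,Sc1,Sc2}. It is de Rham, and its Hodge filtration jumps only at $0$ and $k-1$. For $v$ outside a finite set and $v\nmid\ell$, the characteristic polynomial $P_v$ of geometric Frobenius has integer coefficients and is independent of $\ell$, and its roots have absolute value $\mathrm Nv^{(k-1)/2}$. If $v\mid\ell$, then $W$ is crystalline at $v$, and $P_v$ is the characteristic polynomial of crystalline Frobenius~\cite{KMe}.
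\item[(F2)] The rank and the component group of $G_\ell$ are independent of $\ell$. Suppose $G_\ell$ is connected. Then for a density one set of $v$, which we call \emph{generic}, the multiplicative group $\Phi_v$ generated by the roots of $P_v$ has the same rank as $G_\ell$ (Serre~\cite{Se3}; see~\cite[Theorem 1.2]{LP}).
\item[(F3)] Suppose $G_\ell$ is connected. Let $G_\ell^{\rm ss}$ be its quotient by the radical, with universal cover $G_\ell^{\rm sc}$. For a density one set of $\ell$, the inverse image in $G^{\rm sc}_\ell(\Q_\ell)$ of the Galois image in $G^{\rm ss}_\ell(\Q_\ell)$ is a hyperspecial maximal compact subgroup~\cite[Theorem 3.17]{La}.
\end{itemize}
By Lemma~\ref{Lconn} we may, and do, take $F$ so large that $G_{k,\ell}$ is connected for all $k$ and $\ell$. The constituents then remain irreducible over every finite extension of~$F$.

\subsection{Colliding cusps}
For a finite extension $F'/F$, let $\cX_{F'}$ be the normalization of the $j$-line $\PP^1_{\cO_{F'}}$ in $X_{F'}$. Let $\qq$ be a finite place of $\ov F$. Two distinct cusps of $\G$ \emph{collide at $\qq$} if their reductions at $\qq$ in $\cX_{F'}$ coincide for every $F'$.

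\begin{thm}\label{T1}
Let $\G$ have level $N$. Two of its cusps collide at some place in each of the following cases:

\emph{(a)} $\G$ is a noncongruence subgroup contained in $\G(N)$;

\emph{(b)} the index of $\G$ exceeds a bound depending only on $N$.
\end{thm}

\subsection{Monodromy groups and Frobenius polynomials}
The next two theorems are proved under the following hypothesis.

\begin{hypo}\label{h}
Two cusps of $\G$ collide at a place $\qq$ above the prime $q$. Moreover, either $k$ is even or $\G\subset\G(N)$.
\end{hypo}

\begin{thm}\label{T2}
Under Assumption~\ref{h} there is a constant $C$ with the following property. For all $k\ge C$ and all $\ell\ne q$, the group $G_{k,\ell}$ has a simple factor over $\ov\Q_\ell$ that is isogenous to $\SL_n$, $\Sp_n$ or $\SO_n$, with
\[ n\ge k-C. \]
On some constituent of $W_{k,\ell}$, this factor acts as a sum of at most $C$ copies of its standard representation.
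\end{thm}

\begin{thm}\label{T3}
Under Assumption~\ref{h}, let $k$ be sufficiently large in terms of $\G$, and let $L$ be any number field. For a density one set of primes $v$ of $F$, the Galois group of $P_v$ over $L$ has a composition factor $A_m$ with $m\ge k/3$. In particular, $P_v$ has an irreducible factor over $L$ of degree at least $k/3$.
\end{thm}

\subsection{Applications}
Together these theorems give a converse to the theory of Eichler, Shimura and Deligne. They also show that nothing lies between dimension two and linear growth.

\begin{cor}\label{C1}
Let $\G$ be any subgroup of level $N$, and let $W_{k,\ell}$ and $P_v$ be attached to $\G\cap\G(N)$. Exactly one of the following holds.

\emph{(a)} The group $\G$ is a congruence subgroup. All constituents of all $W_{k,\ell}$ have dimension at most $2$. For each $k$ there is a number field over which every $P_v$ splits into factors of degree at most $2$.

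\emph{(b)} The group $\G$ is a noncongruence subgroup, and the conclusions of Theorems~\ref{T2} and~\ref{T3} hold for all large $k$. In particular, for all $\ell$ but one, $W_{k,\ell}$ has a constituent of dimension at least $k-C$.
\end{cor}

\begin{proof}
In case (a), $W\otimes\ov\Q_\ell$ is contained in a sum of representations attached to newforms~\cite{D1}, and we take the field generated by their coefficients. In case (b), Theorem~\ref{T1}(a) applies to $\G\cap\G(N)$.
\end{proof}

Thus in case (b) no family of operators commuting with the Galois action can replace the Hecke operators: any commuting family of this kind has a joint generalized eigenspace of dimension at least $k-C$. Theorem~\ref{T1}(b) gives a second application.

\begin{cor}\label{C2}
Fix $N$. For all but finitely many subgroups $\G$ of level $N$, the conclusions of Theorems~\ref{T2} and~\ref{T3} hold for $\G$ itself in every large even weight.
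\end{cor}

\begin{remark*}
For the finitely many remaining groups of level $N$, such as those with a single cusp, we obtain the result only for $\G\cap\G(N)$. The constituent we find occupies a positive proportion of $W$, and we do not determine the other constituents. The method says nothing about Maeda's conjecture for congruence subgroups.
\end{remark*}

\section{Inertia at a prime where two cusps collide}\label{sec3}

In this section Assumption~\ref{h} is in force and $\ell\ne q$. Let $K$ be a finite extension of the completion of $F$ at $\qq$, which we enlarge freely, with ring of integers $\cO$ and uniformizer $\varpi$. For an $\ell$-adic representation $V$ of $\Gal(\ov K/K)$, fix a lift of geometric Frobenius. Let $V_i$ be the sum of its generalized eigenspaces for eigenvalues that are Weil numbers of weight $i$. The logarithm of the unipotent part of inertia is a nilpotent operator $\cN$, which maps $V_i$ to $V_{i-2}$.

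\subsection{The sheaf near $j=\infty$}
Let $\cG$ be the sheaf on $\PP^1_F$ obtained by pushing forward $\iota_!\cF$ from $\wt X$ and taking invariants under $\G/\wt\G$. Put $M=H^1(\PP^1_{\ov F},\cG)$. There is an exact sequence of Galois representations
\begin{equation}\label{eB}
0\longrightarrow B\longrightarrow M\longrightarrow W\longrightarrow0,
\end{equation}
where $B$ comes from the cusps and has weight $0$. We have $\dim B\le C$ and $\dim M\le C(w+1)$.

Put $u=1/j$. Let $S$ be the henselization of $\PP^1_\cO$ at the point $u=0$ of the special fiber, and let $\ov S$ be the geometric generic fiber of its strict henselization. We study
\[ V=H^1(\ov S,\cG), \]
which is the stalk of the nearby cycle sheaf $R^1\Psi\cG$ at this point.

The curve
\[ E_0:\quad y^2+xy=x^3-\frac{36u}{1-1728u}\,x-\frac{u}{1-1728u} \]
is an elliptic curve over $S[1/u]$ with invariant $j$, and it has split multiplicative reduction along $u=0$. By the theory of the Tate curve, its first cohomology sheaf $\cL$ is the extension of $\Q_\ell(-1)$ by $\Q_\ell$ given by the Kummer class of $u$. Hence $\Sym^w\cL$ has a filtration with graded pieces $\Q_\ell(-i)$, $0\le i\le w$. The logarithm of its monodromy around $u=0$ is a morphism $\nu$ that fits into an exact sequence
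\begin{equation}\label{enu}
0\to\Q_\ell\to\Sym^w\cL\xrightarrow{\ \nu\ }\Sym^w\cL(-1)\to\Q_\ell(-w-1)\to0 .
\end{equation}

\begin{lemma}\label{Ltate}
On $\wt Y\times_{\PP^1}S$, the sheaf $\cF$ is the pullback of $\Sym^w\cL$. On the generic fiber of $S$ we have $\cG\simeq\Sym^w\cL\otimes j_*\iota_!\Q_\ell$, where $j$ and $\iota$ refer to $X$.
\end{lemma}

\begin{proof}
Suppose first that $\G\subset\G(N)$, so that $\wt E$ descends to a curve $E$ over $Y$ with constant $N$-torsion. On $Y\times_{\PP^1}S$, the curve $E$ is the twist of $E_0$ by a quadratic character $\chi$. Since $S$ is henselian, $E_0[N]$ contains $\mu_N$, so $E[N]$ contains $\mu_N\otimes\chi$. As $\zeta_N\in F$ and $N\ge3$, the character $\chi$ is trivial. This proves the second statement when $\G\subset\G(N)$. The same argument applied to $\wt\G$ proves the first statement in general.

If $w$ is even, then $\Sym^w$ is canonically unchanged by quadratic twists. The isomorphism in the first statement is then equivariant for $\G/\wt\G$, and the second statement follows by taking invariants.
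\end{proof}

The collision is used only in the next lemma.

\begin{lemma}\label{Lmult}
We have $\dim V_i\le C$ for all $i$, and $V_{2w}\ne0$.
\end{lemma}

\begin{proof}
The scheme $U=X\times_{\PP^1}\ov S$ is a limit of affine curves over $\ov K$, so it has no cohomology in degrees above $1$. It is finite and flat over the connected scheme $\ov S$, so each of its connected components contains a cusp. Therefore $R\Gamma(U,\iota_!\Q_\ell)$ is concentrated in degree $1$. The group $H=H^1(U,\iota_!\Q_\ell)$ contains the cokernel of
\[ \Q_\ell^{\pi_0(U)}\longrightarrow\Q_\ell^{\{\text{cusps}\}}, \]
which has weight $0$.

The strict henselizations of the normal schemes $\cX_{F'}$ are domains. Passing to the limit over $F'$, we see that two colliding cusps lie in the same component of $U$. Thus $H_0\ne0$. By Lemma~\ref{Ltate}, $V$ has a filtration with graded pieces $H(-i)$, $0\le i\le w$. Both claims follow, since $\dim H$ is bounded in terms of a semistable model of $X$.
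\end{proof}

\subsection{Weights and monodromy}
After enlarging $K$, choose a semistable model $\wt\cX$ of $\wt X$ over $\cO$ with a morphism to $\PP^1_\cO$, such that the cusps extend to disjoint sections through the smooth locus. We may assume that its components, its nodes and their branches are rational. Let $Z$ be the part of the special fiber $\wt\cX_s$ lying above $u=0$. Nearby cycles commute with proper pushforward. Hence $V$ is a direct summand of $H^1(Z,R\Psi\iota_!\cF)$, and $H^*_c(\mathbb A^1,R\Psi\cG)$ is a direct summand of $H^*_c(\wt\cX_s\smallsetminus Z,R\Psi\cF)$. Here all cohomology is geometric.

\begin{lemma}\label{Lstring}
The weights of $V$ lie in $[0,2w+2]$, and
\begin{equation}\label{eP}
\cN:V_i\longrightarrow V_{i-2}\quad\text{is bijective for } 3\le i\le 2w+1 .
\end{equation}
\end{lemma}

\begin{proof}
Both properties pass to direct summands. By the five lemma, they also pass to a term of a long exact sequence from its four neighbors. It is therefore enough to check them for the compactly supported cohomology of $R\Psi\iota_!\cF$ on each piece of a stratification of $Z$. We use the reductions of the cusps, the nodes of $\wt\cX_s$ lying in $Z$, and the smooth curves that remain.

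\emph{Cusps.} At the reduction of a cusp, the stalk of $R\Psi\iota_!\Q_\ell$ vanishes. Since $\cF$ is a successive extension of geometrically constant sheaves, the stalk of $R\Psi\iota_!\cF$ vanishes too.

\emph{Curves.} Near one of the smooth curves $D$, the function $u$ equals $\varpi^r$ times a unit, with $r\ge1$. After adjoining the $\ell$-power roots of $\varpi$, the sheaf $\cL$ becomes the Kummer sheaf of a unit, so it extends to a lisse sheaf across $D$. Thus $R\Psi\cF|_D$ is a lisse sheaf, on which $\cN$ acts as $r\nu$. By~\eqref{enu}, the cone of
\[ \cN:R\Gamma_c(D,R\Psi\cF)\longrightarrow R\Gamma_c(D,R\Psi\cF)(-1) \]
is built from shifts of $R\Gamma_c(D,\Q_\ell)$ and $R\Gamma_c(D,\Q_\ell)(-w-1)$. These have weights in $[0,2]$ and $[2w+2,2w+4]$ respectively, which gives~\eqref{eP}. The range of weights follows from the filtration of $\cF$.

\emph{Nodes.} At a node $xy=\varpi^e$, the function $u$ is invertible on the generic fiber. So it equals $x^b\varpi^r$ times a unit, with $b,r\in\Z$. The stalk is the cohomology of the group $\Z_\ell(1)$ of the Kummer tower of $x$, a generator of which acts on $\cF$ by $\exp(b\nu)$. If $b\ne0$, then by~\eqref{enu} the cohomology groups are $\Q_\ell$ and $\Q_\ell(-w-1)$, and both spaces in~\eqref{eP} are zero. If $b=0$, then $r\ge1$, because $u$ vanishes at the node. The stalk is then the fiber of $\Sym^w\cL$ tensored with $\Q_\ell\oplus\Q_\ell(-1)[-1]$, with $\cN=r\nu$, and we conclude as for curves.
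\end{proof}

\begin{lemma}\label{Lgood}
The kernel and cokernel of the restriction map $M\to V$ have weights at most $w+2$.
\end{lemma}

\begin{proof}
They are subquotients of $H^*_c(\wt\cX_s\smallsetminus Z,R\Psi\cF)$. Choose $m\in\{3,4\}$ prime to $q$. The fine moduli scheme $Y(m)$ is finite over the affine $j$-line. By normality, the map $\wt Y\to Y(m)$ extends to the locus $j\ne\infty$ of $\wt\cX$. On this locus $\cF$ therefore extends to a lisse sheaf, pure of weight $w$. So $R^0\Psi\cF=\cF$, and $R^1\Psi\cF$ is the sum of the stalks of $\cF(-1)$ at the nodes. The claim follows from Deligne's bound on weights~\cite[3.3.1]{D2}.
\end{proof}

\subsection{Passing to a constituent}
The preceding lemmas give a long Jordan block in $M$, but a composition series might cut it into short pieces. We exclude this using the purity of determinants of global subrepresentations, as in the irreducibility argument of Taylor and Yoshida~\cite{TY}. Since we control $\cN$ only on $V$, we need a version of that argument which tolerates an error.

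\begin{theorem}\label{Tblock}
There is a constant $a$, independent of $k$ and $\ell\ne q$, such that for $w\ge 2a$ the operator $\cN$ has a Jordan block of size at least $k-a$ on some constituent of $W$.
\end{theorem}

\begin{proof}
Extend scalars to $\ov\Q_\ell$. Fix $C\ge1$ for which the bounds after~\eqref{eB} and in Lemma~\ref{Lmult} hold, and let $a>12C$ be an even integer. Let $W'\subset W$ be stable under $\Gal(\ov F/F)$. Write $M'$ for its inverse image in $M$, write $V'$ for the image of $M'$ in $V$, and put $m_i=\dim V'_i$.

The character $\det W'$ is Hodge--Tate, so it comes from an algebraic Hecke character~\cite[Ch.~III]{Se1}. By (F1) this character has weight $(w+1)\dim W'$ at almost every prime, hence at every prime not dividing $\ell$. So the weights of $W'$ at $\qq$ have average exactly $w+1$.

Now sum the quantity $w+1-(\text{weight})$ over the Frobenius eigenvalues on $M'$. By~\eqref{eB} the total is $(w+1)\dim B\le C(w+1)$. By Lemma~\ref{Lgood}, the kernel of $M'\to V'$ contributes at least $-\dim M\ge-C(w+1)$. Putting $\delta_i=m_i-m_{2w+2-i}$, we get
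\[ \sum_{i=0}^{w}(w+1-i)\,\delta_i\le 2C(w+1). \]
Since $\delta_0\ge-C$, it follows that
\begin{equation}\label{ebal}
\sum_{i=1}^{w}(w+1-i)\,\delta_i\le 3C(w+1).
\end{equation}

The subspace $V'$ is stable under $\cN$, so~\eqref{eP} gives $m_i\le m_{i-2}$ for $3\le i\le 2w+1$. Consequently $\delta_i\ge0$ for $1\le i\le w$, and $\delta_2\ge\delta_4\ge\dots\ge\delta_a$. If $\delta_a\ge1$, the left side of~\eqref{ebal} would be at least $\frac a2\cdot\frac{w+1}2>3C(w+1)$. Therefore $\delta_a=0$, and the injective map
\begin{equation}\label{ebij}
\cN^{w+1-a}:V'_{2w+2-a}\longrightarrow V'_a
\end{equation}
is bijective, for every choice of $W'$.

Take a composition series $0=W^0\subset\dots\subset W^s=W$, with corresponding subspaces $V^0\subset\dots\subset V^s$ of $V$. The space $V^0$ has weight $0$. By Lemmas~\ref{Lmult} and~\ref{Lgood}, $V^s$ contains $V_{2w}\ne0$, so $V^s_{2w+2-a}\ne0$ by~\eqref{eP}. Hence some $V^h/V^{h-1}$ is nonzero in weight $2w+2-a$. The map~\eqref{ebij} is bijective for both $V^h$ and $V^{h-1}$, so $\cN^{w+1-a}\ne0$ on $V^h/V^{h-1}$. This is a quotient of $W^h/W^{h-1}$, which therefore has a Jordan block of size at least $w+2-a$.
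\end{proof}

\section{Monodromy groups and Frobenius polynomials}\label{sec4}

\subsection{Two preliminary lemmas}
We first justify the choice of $F$ in \S\ref{s2.1}.

\begin{lemma}\label{Lconn}
There is a finite extension of $F$ over which $G_{k,\ell}$ is connected for all $k$ and $\ell$.
\end{lemma}

\begin{proof}
For $\ell\in\{3,5\}$, let $\pi:Y_\ell\to\wt Y$ be the scheme of bases of $\wt E[\ell]$. Enlarge $F$ so that its Galois group acts trivially on $H^1_c(Y_{\ell,\ov F},\FF_\ell)$. The sheaf $\Sym^wR^1f_*\FF_\ell$ embeds in $(\pi_*\FF_\ell)^{w+1}$, and $H^1_c$ is left exact on lisse sheaves over an affine curve. So the Galois group acts trivially modulo $\ell$ on a lattice in $H^1_c(\wt Y_{\ov F},\cF)$, and its image is a pro-$\ell$ group for every $k$. By (F2), the component group is both a $3$-group and a $5$-group.
\end{proof}

A long Jordan block could come from a high symmetric power of $\SL_2$. The next lemma rules this out. It is a form of a theorem of Pink~\cite[Theorem 3.18]{Pi}, whose argument we repeat because $W$ is only a summand of a cohomology group.

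\begin{lemma}\label{Lpink}
Let $T$ be a maximal torus of $G_\ell$ over $\ov\Q_\ell$. The space $X_*(T)\otimes\Q$ is spanned by cocharacters whose weights on the semisimplification of $W$ lie in $\{0,k-1\}$.
\end{lemma}

\begin{proof}
Choose a generic prime $v$ with $F_v=\Q_p$ and $p\ne\ell$. In any of the groups $G_{\ell'}$, a semisimple element with characteristic polynomial $P_v$ generates a Zariski dense subgroup of a maximal torus. The character group of this torus is thereby identified with $\Phi_v$, and its weights on the representation with the roots of $P_v$.

Let $\Sigma$ be the set of homomorphisms $\Phi_v\to\Z$ that take values in $\{0,k-1\}$ on the roots of $P_v$. We must show that an element $\chi\in\Phi_v$ killed by $\Sigma$ is trivial.

Fix an embedding $\ov\Q\subset\ov\Q_p$. The functor $D_{\rm cris}$ at $v$ is a fiber functor on the representations of $G_p$, and over $\ov\Q_p$ it is isomorphic to the forgetful functor. Crystalline Frobenius thus gives an element of $G_p(\ov\Q_p)$ with characteristic polynomial $P_v$. Let $T'$ be the maximal torus containing its semisimple part. The Hodge filtration is split by a cocharacter $\mu$ of $G_p$, and all conjugates of $\mu$ in $T'$ belong to $\Sigma$.

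Consider the irreducible representation of $G_p$ with extremal weight $\chi$. Its weights lie in the convex hull of the Weyl orbit of $\chi$, so $\mu$ acts trivially on it. It is therefore a crystalline representation with trivial Hodge filtration, and all its Frobenius slopes vanish. In particular, the algebraic number $\chi$ is a unit in $\ov\Q_p$.

The set $\Sigma$ is stable under $\Gal(\ov\Q/\Q)$, so $\chi$ is a unit at every place above $p$. By (F1) it is a unit at the other finite places, and all its complex conjugates have the same absolute value. By Kronecker's theorem it is a root of unity. Since $\Phi_v$ is torsion-free, $\chi=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
Let $U$ be the constituent given by Theorem~\ref{Tblock}. As a representation of the derived Lie algebra of $G_\ell$, it is a tensor product $U_1\otimes\dots\otimes U_s$ of irreducible representations of the simple factors. The nilpotent element $\cN$ lies in this Lie algebra. Let $b_i$ be the size of its largest Jordan block on $U_i$, numbered so that $b_1$ is the largest. Then
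\[ 1+\sum_i(b_i-1)\ge k-a,\qquad \prod_ib_i\le\dim U\le Ck. \]

Only $O(\log k)$ of the $b_i$ exceed $1$, so $b_1\gg k/\log k$. Hence $b=\prod_{i>1}b_i$ is $O(\log k)$. Since $\sum_{i>1}(b_i-1)<b$, we get $b_1\ge k-a-b\ge k/2$ for large $k$. This in turn gives
\begin{equation}\label{etens}
b\le\prod_{i>1}\dim U_i\le2C,\qquad b_1\ge k-a-2C,\qquad \dim U_1\le 2Cb_1 .
\end{equation}

Let $H$ be the simple factor acting on $U_1$. One of the cocharacters in Lemma~\ref{Lpink} has nonzero component in $H$, and this component has exactly two weights on $U_1$. Such pairs $(H,U_1)$ are classified in~\cite[\S3]{Se2} and~\cite[Table 4.2]{Pi}. The representation $U_1$ is one of the following:
\begin{itemize}
\item the standard representation of $\SL_n$ (up to duality), $\Sp_n$ or $\SO_n$;
\item an exterior power $\Lambda^t$ of the standard representation of $\SL_n$, with $2\le t\le n-2$;
\item a spin or half-spin representation.
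\end{itemize}

In a representation of highest weight $\lambda$, a nilpotent element has Jordan blocks of size at most $1+\langle\lambda,2\rho^\vee\rangle$. For $\Lambda^t$ this bound is $1+t(n-t)$, while the dimension is $\binom nt$. For a spin or half-spin representation in rank $r$ it is at most $1+r(r+1)/2$, while the dimension is at least $2^{r-1}$. In both cases the last inequality in~\eqref{etens} bounds the rank of $H$, and hence $b_1$, in terms of $C$. For large $k$ this is impossible. So $U_1$ is a standard representation, of dimension $n\ge b_1$, and the theorem follows from~\eqref{etens}. \qed

\subsection{Proof of Theorem~\ref{T3}}
Let $C$ be as in Theorem~\ref{T2}, increased if necessary so that $\dim W\le Ck$.

\begin{lemma}\label{Lprime}
Let $r\le(k-C)/2$ be a prime. For a density one set of $v$, the order of the Galois group of $P_v$ over $L$ is divisible by $r$.
\end{lemma}

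\begin{proof}
Fix a generic prime $v_0$. Consider the large primes $\ell$ that satisfy (F3) and split completely both in $L$ and in the splitting field of $P_{v_0}$. There are infinitely many of them. For such $\ell$, the maximal torus determined by $\Fr_{v_0}$ is split, so $G_\ell$ is split.

Let $H$ be the adjoint simple quotient of $G_\ell$ given by Theorem~\ref{T2}. By (F3), the Galois image in $H(\Q_\ell)$ normalizes a hyperspecial subgroup of $H^{\rm sc}(\Q_\ell)$ and contains its image. So, for the corresponding split model, it lies in $H(\Z_\ell)$. Its reduction contains the simple group $H(\FF_\ell)^+$, the image of $H^{\rm sc}(\FF_\ell)$.

Call $h\in H(\FF_\ell)$ \emph{good} if $\operatorname{Ad}h$ has an eigenvalue of degree $r$ over $\FF_\ell$. The eigenvalues of $\operatorname{Ad}\Fr_v$ are quotients of roots of $P_v$, and $\ell$ splits in $L$. Hence the conclusion of the lemma holds for $v$ whenever the image of $\Fr_v$ is good.

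The Weyl group $\Omega$ of $H$ contains $S_{\lfloor n/2\rfloor}$, so it has an element $\sigma$ of order $r$. Let $T_\sigma$ be a maximal torus of type $\sigma$ over $\FF_\ell$. Frobenius has an orbit of length $r$ on its roots, and $T_\sigma(\FF_\ell)$ surjects onto the abelian group $H(\FF_\ell)/H(\FF_\ell)^+$. On all but a proportion $O_k(1/\ell)$ of $T_\sigma(\FF_\ell)$, the roots take distinct values different from $1$. These elements are good. The centralizer of each has order at most $|\Omega|\,|T_\sigma(\FF_\ell)|$, and its conjugacy class meets $T_\sigma$ in at most $|\Omega|$ points. So for large $\ell$, the good elements form a proportion at least $c=c(k)>0$ of every coset of $H(\FF_\ell)^+$.

Now take $s$ such primes $\ell_1,\dots,\ell_s$, with groups $H_1,\dots,H_s$. The simple groups $H_i(\FF_{\ell_i})^+$ are pairwise non-isomorphic. By Goursat's lemma, the Galois image in $\prod_i H_i(\FF_{\ell_i})$ contains their product. By Chebotarev's theorem, the primes $v$ that are good for none of the $\ell_i$ have density at most $(1-c)^s$. Let $s\to\infty$.
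\end{proof}

By the lemma, for a density one set of $v$ the Galois group $\Delta$ of $P_v$ over $L$ has order divisible by every prime in $[k/3,(k-C)/2]$. For large $k$ the product of these primes exceeds $e^{k/7}$.

The group $\Delta$ acts faithfully on at most $Ck$ roots. On each orbit choose a maximal chain of block systems. This embeds the action on the orbit in an iterated wreath product of primitive groups, whose degrees multiply to the size of the orbit. Each of our primes divides the order of one of these primitive groups, which must then have degree at least $k/3$. For large $k$ there is at most one such group per orbit, hence at most $3C$ in all. So one of them, of degree $m\in[k/3,Ck]$, has order at least $e^{k/(21C)}$.

A primitive group of degree $m$ that does not contain $A_m$ has order less than $50\,m^{\sqrt m}$~\cite{Ma}. Hence this group contains $A_m$ when $k$ is large. It is induced by the stabilizer of a block with at most $3C$ translates. The subgroup of $\Delta$ stabilizing all these translates is normal of bounded index, so its image still contains $A_m$. Therefore $A_m$ is a composition factor of $\Delta$. \qed

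\section{Existence of colliding cusps}\label{sec5}

Suppose that no two cusps of $\G$ collide at any place. The closures of the cusps in $\cX_F$ meet above only finitely many primes. After enlarging $F$, we may therefore assume that they are disjoint sections of $\cX=\cX_F$. We show that this is impossible in each of the two cases of Theorem~\ref{T1}.

\subsection{Proof of Theorem~\ref{T1}(a)}
We use the unbounded denominators theorem~\cite[Theorem 1.0.1]{CDT}, in its version over number fields stated just after that theorem. It says that a modular form for a subgroup of finite index in $\SL_2(\Z)$, holomorphic on the upper half-plane and at $\infty$, whose Fourier coefficients lie in the ring of integers of a number field, is modular for a congruence subgroup.

Since $\G\subset\G(N)$ has level $N$, the map $X\to X(N)$ is \'etale. Put $t=e^{2\pi i\tau/N}$. Fix a prime $\mathfrak p$ of $F$, and let $A$ be the completed local ring of $\cX$ at the reduction of the cusp $\infty$. The corresponding ring for $X(N)$ is $\cO_{F,\mathfrak p}[[t]]$~\cite[Theorem 10.9.1]{KM}. The ring $A$ is normal of dimension two and finite over this regular ring, hence free over it. Setting $t=0$ and using \'etaleness on the generic fiber, we see that its rank is the number of cusps passing through the given point. This number is one, so $A=\cO_{F,\mathfrak p}[[t]]$.

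Let $g$ be integral over $\cO_F[j]$ and generate the function field of $X$ over $F(j)$. Then $g\in A[j]=\cO_{F,\mathfrak p}[[t]][1/t]$ for every $\mathfrak p$, so the Fourier coefficients of $g$ lie in $\cO_F$. Multiplying $g$ by a power of the discriminant form and applying the theorem, we find that $g$ is invariant under some $\G(N')$, where we may take $N\mid N'$. Thus $\G(N')\subset\pm\G$. Since $-1\notin\G(N)$, we get $\G(N')\subset\G$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{T1}(b)}
The argument adapts that of Ihara~\cite{Ih} and Bost~\cite{Bo}; see also~\cite{BC}. The gain in conformal radius that comes from bounded cusp widths is the one exploited in~\cite{CDT}.

We use Bost's intersection pairing for divisors with $L^2_1$ Green functions on normal projective arithmetic surfaces~\cite[\S5]{Bo}. We divide it by $[F:\Q]$, and normalize Green functions to have singularity $-\log|g|$ along the divisor of $g$. The Hodge index theorem gives
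\begin{equation}\label{eHI}
\widehat D_1\cdot\widehat D_2\ge\big(\widehat D_1^2\,\widehat D_2^2\big)^{1/2}
\end{equation}
whenever both divisors have positive generic degree and positive self-intersection.

Replacing $N$ by a multiple, assume $N\ge7$. Let $\DD$ be the unit disc, and let $\varphi:\DD\to\PP^1(\C)$ be the universal covering of the orbifold with orders $3,2,N$ at $j=0,1728,\infty$. We take $\varphi(0)=\infty$, so that $1/\varphi(z)=\kappa z^N+\cdots$.

The modular function $j$, viewed as a function of $t=e^{2\pi i\tau/N}\in\DD$, lifts through $\varphi$ to a map $\psi:\DD\to\DD$ fixing $0$. This map is not surjective, since $j$ has only one pole. By Schwarz's lemma $|\psi'(0)|<1$. As $1/j=t^N+\cdots$, we get $|\kappa|>1$. Choose $r<1$ such that
\[ \eta=\log(|\kappa|r^N)>0, \]
and put $\gamma(z)=\max(0,\log(r/|z|))$. Then $\widehat D=(\infty,\varphi_*\gamma)$ is an arithmetic divisor on $\PP^1_{\cO_F}$. The numbers $\eta$ and $\widehat D^2$ depend only on $N$.

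Let $d$ be the degree of $j:X\to\PP^1$. Its ramification indices divide the orders of the orbifold, so for each complex embedding of $F$ the map $\varphi$ has $d$ lifts $\wt\varphi:\DD\to X(\C)$. For a cusp $c$ of width $e_c\le N$, with closure $s_c$ in $\cX$, put
\[ \widehat D_c=(e_cs_c,\,g_c),\qquad g_c=\sum_{\wt\varphi(0)=c}\wt\varphi_*\gamma . \]
Then $j^*\widehat D=\sum_c\widehat D_c$.

Because the sections $s_c$ are disjoint, $u=1/j$ is a local equation for $e_cs_c$ along all of $s_c$. The height of $s_c$ with respect to $\widehat D_c$ is therefore the average, over the complex embeddings, of the value of $g_c+\log|u|$ at $c$. For $x$ near $c$, the equation $\varphi(z)=j(x)$ has $N$ solutions near $0$, and each contributes $\gamma(z)$ to $g_c(x)$. Hence
\[ g_c(x)\ge N\log r-\log|u(x)/\kappa|+o(1)=\eta-\log|u(x)|+o(1), \]
and the height of $s_c$ is at least $\eta$.

The self-intersection $\widehat D_c^2$ is $e_c$ times this height, plus the integral of $g_c\ge0$ against its curvature measure. That measure is positive, being a sum of direct images of the uniform measure on $|z|=r$. So $\widehat D_c^2\ge\eta$. There are at least $d/N$ cusps, and~\eqref{eHI} yields
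\[ d\,\widehat D^2=\Big(\sum_c\widehat D_c\Big)^2\ge\Big(\frac dN\Big)^2\eta . \]
Thus $d\le N^2\widehat D^2/\eta$. The index of $\G$ is at most $2d$, so it is bounded in terms of~$N$. \qed

\begin{thebibliography}{ALLL}

\bibitem[ALLL]{ALLL} A.O.L. Atkin, W.-C.W. Li, T. Liu, L. Long, \emph{Galois representations with quaternion multiplication associated to noncongruence modular forms}. Trans. Amer. Math. Soc. 365 (2013).

\bibitem[ASD]{ASD} A.O.L. Atkin, H.P.F. Swinnerton-Dyer, \emph{Modular forms on noncongruence subgroups}. Proc. Sympos. Pure Math. 19 (1971).

\bibitem[Be]{Be} G. Berger, \emph{Hecke operators on noncongruence subgroups}. C. R. Acad. Sci. Paris 319 (1994).

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}. Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem[BC]{BC} J.-B. Bost, F. Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}. arXiv:2206.14242.

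\bibitem[CDT]{CDT} F. Calegari, V. Dimitrov, Y. Tang, \emph{The unbounded denominators conjecture}. J. Amer. Math. Soc. 38 (2025); arXiv:2109.09040.

\bibitem[D1]{D1} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}. S\'eminaire Bourbaki, exp. 355 (1969).

\bibitem[D2]{D2} P. Deligne, \emph{La conjecture de Weil II}. Publ. Math. IH\'ES 52 (1980).

\bibitem[Ih]{Ih} Y. Ihara, \emph{Horizontal divisors on arithmetic surfaces associated with Bely\u{\i} uniformizations}. In: The Grothendieck theory of dessins d'enfants, LMS Lecture Note Ser. 200 (1994).

\bibitem[KM]{KM} N. Katz, B. Mazur, \emph{Arithmetic moduli of elliptic curves}. Ann. of Math. Studies 108 (1985).

\bibitem[KMe]{KMe} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}. Invent. Math. 23 (1974).

\bibitem[La]{La} M. Larsen, \emph{Maximality of Galois actions for compatible systems}. Duke Math. J. 80 (1995).

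\bibitem[LP]{LP} M. Larsen, R. Pink, \emph{A connectedness criterion for $\ell$-adic Galois representations}. Israel J. Math. 97 (1997).

\bibitem[LLL]{LLL} W.-C.W. Li, T. Liu, L. Long, \emph{Potentially $\GL_2$-type Galois representations associated to noncongruence modular forms}. arXiv:1609.06414.

\bibitem[LLY]{LLY} W.-C.W. Li, L. Long, Z. Yang, \emph{On Atkin--Swinnerton-Dyer congruence relations}. J. Number Theory 113 (2005).

\bibitem[Ma]{Ma} A. Mar\'oti, \emph{On the orders of primitive groups}. J. Algebra 258 (2002).

\bibitem[Pi]{Pi} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}. J. Reine Angew. Math. 495 (1998).

\bibitem[P1]{P1} A.A. Popa, \emph{On the trace formula for Hecke operators on congruence subgroups}. Proc. Amer. Math. Soc. 146 (2018).

\bibitem[P2]{P2} A.A. Popa, \emph{On the trace formula for Hecke operators on congruence subgroups, II}. Res. Math. Sci. 5 (2018).

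\bibitem[Sc1]{Sc1} A.J. Scholl, \emph{Modular forms and de Rham cohomology; Atkin--Swinnerton-Dyer congruences}. Invent. Math. 79 (1985).

\bibitem[Sc2]{Sc2} A.J. Scholl, \emph{Motives for modular forms}. Invent. Math. 100 (1990).

\bibitem[Sc3]{Sc3} A.J. Scholl, \emph{Vanishing cycles and non-classical parabolic cohomology}. Invent. Math. 124 (1996).

\bibitem[Sc4]{Sc4} A.J. Scholl, \emph{On some $\ell$-adic representations of $\Gal(\ov\Q/\Q)$ attached to noncongruence subgroups}. Bull. London Math. Soc. 38 (2006); arXiv:math/0402111.

\bibitem[Se1]{Se1} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}. Benjamin (1968).

\bibitem[Se2]{Se2} J.-P. Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}. Ast\'erisque 65 (1979).

\bibitem[Se3]{Se3} J.-P. Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}. \OE uvres IV, no. 133.

\bibitem[TY]{TY} R. Taylor, T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}. J. Amer. Math. Soc. 20 (2007).

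\bibitem[Th]{Th} J.G. Thompson, \emph{Hecke operators and noncongruence subgroups} (with a letter from J.-P. Serre). In: Group theory (Singapore, 1987), de Gruyter (1989).

\end{thebibliography}

\end{document}
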